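\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[teo]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ee}{\mathbb{E}}

\begin{document}

\begin{center}
\Large Minimal F{\o}lner sets and harmonic functions with $\ell^p$-gradient.
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{.6cm}

\centerline{\textsc{Abstract}}

\begin{center}
\parbox{10cm}{\small
We give a short proof of Gournay's theorem that a stretched exponential lower bound on the return probability of a group forces its harmonic functions with gradient in $\ell^p$ to be constant. The proof uses only amenability. It rests on the choice of a smallest set satisfying a perturbed F{\o}lner condition. It also shows that finitely generated amenable groups have trivial reduced $\ell^p$-cohomology in degree one for $1<p<\infty$.
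}
\end{center}

\section{Introduction}\label{s-intro}

This note is concerned with harmonic functions on a Cayley graph whose increments along the edges are $p$-summable for some finite $p$. Such functions are closely tied to reduced $\ell^p$-cohomology in degree one, see \cite{Go}. Gromov \cite[\S 8.$A_1$]{Gro} asked whether the reduced $\ell^p$-cohomology of an amenable group must vanish. Cheeger \& Gromov \cite{ChG} had treated $p=2$. For $1<p<\infty$ and in degree one, vanishing is known for several classes, among them polycyclic groups (Tessera \cite{Tes}) and groups of subexponential growth (Gournay \cite{Go}).

More recently, Gournay \cite[Theorem 1.1]{Go-rad} showed that harmonic functions with gradient in $\ell^p$ are constant if the probability $\rho_n$ that a random walk is back at its starting point at (even) time $n$ satisfies
\begin{equation}\label{eq-ret}
\rho_n \geq K_1 e^{-K_2 n^\gamma} \qquad \text{for some } K_1,K_2>0 \text{ and } 0<\gamma<1 .
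\end{equation}
Here is a statement which contains that theorem and is easier to prove.

\begin{teo}[see \S\ref{ss-proof}]\label{t-main}
Let $G$ be a finitely generated amenable group and let $1\le p<\infty$. On any Cayley graph of $G$, every harmonic function with gradient in $\ell^p$ is constant. In particular, this holds if $G$ satisfies \eqref{eq-ret}.
\end{teo}

The same argument answers Gromov's question in degree one (Corollary \ref{c-coh}). This case is still referred to as a conjecture in \cite[\S 5]{OTY}, and we know of no earlier proof.

The proof in \cite{Go-rad} builds transport patterns by inverting the Laplacian on isoperimetrically optimal sets. It needs $\ell^p$-spectral gaps, heat kernel bounds, an estimate on exit times, and the lower bounds of Le Coz \& Gournay \cite{CG} on the Cheeger constant of these sets. All of this is replaced below by one observation. A smallest non-empty set with
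\[
|\del F| \le \eps |F| + c|F|^\theta \qquad (0<\theta<1)
\]
satisfies a relative isoperimetric inequality whose constant \emph{does not depend on $\eps$}. In groups of superpolynomial growth such sets contain arbitrarily large balls. The corresponding Sobolev inequality then shows that every function with gradient in $\ell^p$ has a limit at infinity, and the maximum principle concludes.

The closest precedent for this observation is \cite[Lemma 3.2]{CG}, where an optimal set is cut in two and the three boundaries are compared. We use the same comparison; the difference is the concave term $c|F|^\theta$. Obtaining expansion from a set which is extremal for a perturbed density is also the idea behind the sublinear expanders of Koml\'os \& Szemer\'edi \cite{KS}. The other steps are known arguments, credited where they occur and proved in full. Beyond textbook facts, the proof of Theorem \ref{t-main} quotes only the amenability criteria of F{\o}lner and Kesten.

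The plan is the following. \S\ref{ss-not} fixes the notation, \S\ref{ss-min} constructs the sets and \S\ref{ss-sob} derives the limit at infinity. \S\ref{ss-growth} shows that the isoperimetric hypothesis used in \S\ref{s-iso} holds as soon as there is a non-constant harmonic function with gradient in $\ell^p$. The theorem is proved in \S\ref{ss-proof}, and \S\ref{ss-coh} deals with cohomology.

\section{Isoperimetry and functions with gradient in $\ell^p$}\label{s-iso}

\subsection{Notation and definitions}\label{ss-not}

Throughout, $G$ is a group with identity $o$ and $S$ is a finite symmetric generating set, with $d=|S|$. The Cayley graph has (oriented) edges $E=\{(x,xs) \mid x\in G,\ s\in S\}$, so left translations are graph automorphisms. The ball of radius $r$ about $o$ is $B_r$. For $A,A'\subset G$, put
\[
E(A,A') = E\cap (A\times A') \qquad\text{and}\qquad \del A = E(A,G\setminus A).
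\]

The \textbf{gradient} of $f:G\to\rr$ is the function $\nabla f(x,y)=f(y)-f(x)$ on $E$. The function $f$ is \textbf{harmonic} if $f(x)=\frac1d\sum_{s\in S}f(xs)$ for all $x$. A harmonic function which attains its supremum or its infimum is constant (the maximum principle).

By F{\o}lner's criterion \cite{Fol}, $G$ is \textbf{amenable} if and only if $\inf |\del F|/|F|=0$, where $F$ runs over the non-empty finite sets; this holds for any choice of $S$. As usual, the step distribution of a random walk is symmetric and its support generates $G$. By Kesten's criterion \cite{Kes}, $G$ is amenable if $\rho_{2n}^{1/2n}\to1$ for such a walk. Hence \eqref{eq-ret} implies amenability.

\subsection{Minimal F{\o}lner sets}\label{ss-min}

Given $0<\theta<1$ and $c>0$, consider the isoperimetric inequality
\begin{equation}\label{eq-iso}
|\del A| \ge 2c\,|A|^\theta \qquad\text{for all finite } A\subset G .
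\end{equation}
In an amenable group it passes to the graphs induced on some arbitrarily large finite sets.

\begin{lem}\label{l-min}
Assume $G$ is amenable and satisfies \eqref{eq-iso}. Let $\kappa=c(1-\theta)/2$. For every $r$ there is a finite set $F\supset B_r$ such that
\begin{equation}\label{eq-rel}
|E(A,F\setminus A)| \ge \kappa\,|A|^\theta \qquad\text{for all } A\subset F \text{ with } |A|\le |F|/2 .
\end{equation}
\end{lem}

\begin{proof}
Let $\eps=1/(3|B_r|)$. By amenability, some non-empty finite set $F$ satisfies
\begin{equation}\label{eq-fol}
|\del F| \le \eps|F| + c|F|^\theta .
\end{equation}
Take one of least cardinality.

Split $F$ into non-empty sets $A$ and $A'$, of cardinalities $a\le b$. Neither satisfies \eqref{eq-fol}, by minimality. The terms in $\eps$ cancel when the three inequalities are combined:
\[
2|E(A,A')| = |\del A|+|\del A'|-|\del F| > c\big(a^\theta+b^\theta-(a+b)^\theta\big).
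\]
Since $(a+b)^\theta-b^\theta\le\theta a b^{\theta-1}\le\theta a^\theta$, this proves \eqref{eq-rel}.

Next, \eqref{eq-iso} and \eqref{eq-fol} give $|\del F|\le\eps|F|+\frac12|\del F|$, that is $|\del F|\le2\eps|F|$. If $x\in F$ and $xB_r\not\subset F$, then $x$ is within distance $r$ of the initial vertex of an edge of $\del F$. There are at most $|B_r|\,|\del F|\le\frac23|F|$ such points. So $xB_r\subset F$ for some $x$, and the translate $x^{-1}F$ has both required properties.
\end{proof}

\begin{rmk}
As a bound on the Cheeger constant of $F$, \eqref{eq-rel} only gives $\kappa|F|^{\theta-1}$. This is much weaker than the negative power of $\ln|F|$ used in \cite{Go-rad}. What matters here is that the right-hand side of \eqref{eq-rel} does not involve $|F|$ at all.
\end{rmk}

\subsection{A limit at infinity}\label{ss-sob}

The computation in the next proof is the classical passage from isoperimetric to Sobolev inequalities, which goes back to Federer \& Fleming and Maz'ya (see \cite[\S 4]{Woe} for graphs).

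\begin{prop}\label{p-lim}
Let $1<p<\infty$. Assume $G$ is amenable and satisfies \eqref{eq-iso} with $\theta=1-\frac1{2p}$. If $\nabla f\in\ell^pE$, then $f-m\in\ell^{2p}G$ for some $m\in\rr$.
\end{prop}

\begin{proof}
Fix $r$ and take $F\supset B_r$ as in Lemma \ref{l-min}. Let $m_r$ be a median of $f$ on $F$, and let $u:F\to[0,\infty)$ be either the positive or the negative part of $f-m_r$. Put $g=u^{2p-1}$. For $t\ge0$, the set $A_t=\{x\in F\mid g(x)>t\}$ has at most $|F|/2$ elements, and $g=\int_0^\infty\mathbf 1_{A_t}\,dt$. The triangle inequality in $\ell^{1/\theta}F$ and \eqref{eq-rel} give
\begin{align*}
\kappa\,\|u\|_{\ell^{2p}F}^{2p-1}=\kappa\,\|g\|_{\ell^{1/\theta}F}
&\le\int_0^\infty\kappa\,|A_t|^\theta\,dt\\
&\le\int_0^\infty|E(A_t,F\setminus A_t)|\,dt
=\sum_{(x,y)\in E(F,F)}\big(g(x)-g(y)\big)_+ .
\end{align*}
By the mean value theorem, $(g(x)-g(y))_+\le 2p\,u(x)^{2p-2}\,|\nabla f(x,y)|$. By H\"older's inequality, the last sum is therefore at most
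\[
2p\,\Big(d\sum_{x\in F}u(x)^{2p}\Big)^{1-1/p}\|\nabla f\|_{\ell^pE}
\le 2pd\,\|u\|_{\ell^{2p}F}^{2p-2}\,\|\nabla f\|_{\ell^pE}.
\]
Hence $\|u\|_{\ell^{2p}F}\le2pd\,\kappa^{-1}\|\nabla f\|_{\ell^pE}$. Adding the bounds for the two choices of $u$,
\[
\|f-m_r\|_{\ell^{2p}B_r}\le M:=4pd\,\kappa^{-1}\|\nabla f\|_{\ell^pE},
\]
and $M$ does not depend on $r$. In particular $|f(o)-m_r|\le M$, so a subsequence of $(m_r)$ converges to some $m$. Passing to the limit along it gives $\|f-m\|_{\ell^{2p}B_R}\le M$ for every $R$.
\end{proof}

\section{Harmonic functions and reduced $\ell^p$-cohomology}\label{s-harm}

\subsection{Reduction to groups of fast growth}\label{ss-growth}

It remains to secure \eqref{eq-iso}. Groups of polynomial growth carry no non-constant harmonic function with gradient in $c_0$ \cite[Proposition 1.5]{GJ}. The next lemma is a form of this fact which avoids any appeal to the structure of these groups. Its proof is the entropy argument of Erschler \& Karlsson \cite[\S 5]{EK} and Benjamini, Duminil-Copin, Kozma \& Yadin \cite[\S 2]{BDKY}.

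\begin{lem}\label{l-growth}
If there is a non-constant harmonic function $f$ whose gradient tends to $0$ at infinity, then $\ln|B_n|/\ln n\to\infty$.
\end{lem}

\begin{proof}
After translating $f$ and adding a constant, $f(o)=0$ and $f(s_0)\neq0$ for some $s_0\in S$. Let $X_n$ be the simple random walk started at $o$, let $\mu_n$ be its law, and let $H_n=-\sum_x\mu_n(x)\ln\mu_n(x)$, so that $H_n\le\ln|B_n|$.

The group is infinite by the maximum principle. So the walk is not positive recurrent, and $\mu_k(x)\to0$ for each $x$. As $\nabla f$ tends to $0$ at infinity, it follows that $\ee[\nabla f(X_k,X_{k+1})^2]\to0$. The martingale $f(X_k)$ has orthogonal increments, hence
\[
\ee\big[f(X_{n+1})^2\big]=\sum_{k=0}^{n}\ee\big[\nabla f(X_k,X_{k+1})^2\big]=o(n).
\]

For $s\in S$, put $Z_s=\mu_n(s^{-1}X_{n+1})/\mu_{n+1}(X_{n+1})$. From $\mu_{n+1}(x)=\frac1d\sum_s\mu_n(s^{-1}x)$ one reads off that $0\le Z_s\le d$ and
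\[
\ee[Z_s]=1,\qquad \ee[Z_sf(X_{n+1})]=\ee[f(sX_n)]=f(s),\qquad \frac1d\sum_{s\in S}\ee[Z_s\ln Z_s]=H_{n+1}-H_n .
\]
Taylor's formula gives $t\ln t\ge(t-1)+(t-1)^2/(2d)$ on $[0,d]$. Therefore $\sum_s\ee[(Z_s-1)^2]\le2d^2(H_{n+1}-H_n)$. Since $\ee[f(X_{n+1})]=0$, the Cauchy--Schwarz inequality yields
\[
0<f(s_0)^2=\Big(\ee\big[(Z_{s_0}-1)f(X_{n+1})\big]\Big)^2\le2d^2(H_{n+1}-H_n)\cdot o(n).
\]
So $n(H_{n+1}-H_n)\to\infty$, and summing over $n$ gives $H_n/\ln n\to\infty$.
\end{proof}

Growth is turned into isoperimetry by the counting argument of Coulhon \& Saloff-Coste \cite{CSC}.

\begin{lem}\label{l-csc}
If $\ln|B_n|/\ln n\to\infty$, then for every $0<\theta<1$ there is a $c>0$ for which \eqref{eq-iso} holds.
\end{lem}

\begin{proof}
Let $A$ be finite and non-empty, and let $r$ be the least integer with $|B_r|\ge2|A|$. By hypothesis $r\le C|A|^{1-\theta}$, with $C$ independent of $A$. Count the pairs $(x,g)\in A\times B_r$ with $xg\notin A$. Each $x$ lies in at least $|B_r|/2$ of them. Now fix $g=s_1\cdots s_k$ with $s_i\in S$ and $k\le r$. If $xg\notin A$, one of the $k$ steps of the path $x,xs_1,\dots,xg$ is an edge of $\del A$. This edge and its position in the path determine $x$, so $g$ lies in at most $r|\del A|$ pairs. Hence $|\del A|\ge|A|/(2r)\ge|A|^\theta/(2C)$.
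\end{proof}

\subsection{Proof of the main theorem}\label{ss-proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Since $\ell^1E\subset\ell^2E$, one may assume $p>1$. Suppose $f$ is harmonic and non-constant, with $\nabla f\in\ell^pE$. By Lemmas \ref{l-growth} and \ref{l-csc}, \eqref{eq-iso} holds with $\theta=1-\frac1{2p}$. By Proposition \ref{p-lim}, $f$ has a finite limit at infinity. It therefore attains its supremum or its infimum, which contradicts the maximum principle.

The last assertion follows because \eqref{eq-ret} implies amenability (\S\ref{ss-not}).
\end{proof}

\subsection{Vanishing in degree one}\label{ss-coh}

The reduced $\ell^p$-cohomology of $G$ in degree one is trivial exactly when every gradient which lies in $\ell^pE$ is a limit, in $\ell^pE$, of gradients of finitely supported functions. Proposition \ref{p-lim} does not require $f$ to be harmonic, so it applies to this question too.

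\begin{cor}\label{c-coh}
For $1<p<\infty$, every finitely generated amenable group has trivial reduced $\ell^p$-cohomology in degree one.
\end{cor}

\begin{proof}
For groups of subexponential growth the statement is known, see \cite{Go}. Assume $G$ has exponential growth and $\nabla f\in\ell^pE$. By Lemma \ref{l-csc} and Proposition \ref{p-lim}, one may subtract a constant so that $f$ tends to $0$ at infinity. For $t>0$ let $f_t=\max(-t,\min(f,t))$. Then $f-f_t$ is finitely supported. Moreover $|\nabla f_t|\le\min(|\nabla f|,2t)$, so $\|\nabla f_t\|_{\ell^pE}\to0$ as $t\to0$ by dominated convergence.
\end{proof}

\begin{rmk}
Amenability passes to quotients, so Theorem \ref{t-main} covers all quotients of a group satisfying \eqref{eq-ret}, as in \cite{Go-rad}. It also covers iterated wreath products such as $C_2\wr(C_2\wr\zz)$, which are singled out there as likely to be beyond the transport method. It does not extend to $p=\infty$, as the function $f(x)=x$ on $\zz$ shows.
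\end{rmk}

\begin{rmk}
In \S\ref{s-iso} the group structure is needed only once, to move $F$ onto a prescribed ball. This step is essential. Two copies of $\zz^4$ joined by an edge form an amenable graph which satisfies \eqref{eq-iso} with $\theta=3/4$. On this graph, the probability that the random walk eventually stays in the first copy is a non-constant harmonic function with gradient in $\ell^2$.
\end{rmk}

\end{document}
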